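\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{a4wide}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\db}{\bar\partial}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\capa}{cap}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}{Problem}
\newtheorem*{remark}{Remark}

\title[Stability of the Bergman kernel]{Stability of the Bergman kernel and the
$\bar\partial$-Neumann operator on pseudoconvex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
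We determine when the Bergman kernels of a bounded sequence of pseudoconvex domains in $\C^n$ converge to the kernel of a pseudoconvex limit domain. This happens if and only if the Green functions of the ordinary Laplacian converge. No monotonicity and no boundary regularity are assumed. The same condition is equivalent to the convergence of all kernels with plurisubharmonic weights, and to the strong convergence of the $\db$-Neumann operators in any one degree. As applications, we extend Carath\'eodory's kernel theorem to the Bergman kernels of Runge domains in $\C^n$, and we show that relatively compact sublevel sets of plurisubharmonic functions are Bergman complete.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $\Omega\subset\C^n$ be a bounded open set and $\varphi$ a plurisubharmonic (psh) function on $\Omega$. We write $H^2(\Omega,\varphi)$ for the Hilbert space of holomorphic functions $f$ with
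$$
\int_\Omega|f|^2e^{-\varphi}<\infty,
$$
and $K_{\Omega,\varphi}$ for its reproducing kernel. The weight is dropped from the notation when it is zero. Let us say that a sequence of open sets $\{\Omega_j\}$ \emph{absorbs} $\Omega$ if each compact subset of $\Omega$ lies in $\Omega_j$ for all large $j$. The following question comes up whenever a domain is exhausted, rescaled, or replaced by its neighbourhoods.

\begin{problem}\label{pb}
Let $\Omega$ and $\Omega_j$ be pseudoconvex open subsets of a fixed ball, and suppose that $\{\Omega_j\}$ absorbs $\Omega$. When does $K_{\Omega_j}$ converge to $K_\Omega$?
\end{problem}

Ramadanov \cite{Ra} proved convergence when $\Omega_j$ increases to $\Omega$. For decreasing sequences, Skwarczy\'nski \cite{Sk} related the problem to $L^2$-approximation. This link is used by Chen, Forn\ae ss and Wu \cite{CFW}, whose paper is our starting point. They prove density theorems in $H^2(\Omega,\varphi)$ for non-smooth $\Omega$, under quantitative assumptions on how a Stein neighbourhood basis shrinks to $\overline\Omega$. For sequences that are not monotone, convergence is known for smooth perturbations of strongly pseudoconvex domains (Greene--Krantz \cite{GK}), and for Hausdorff convergence of the complements when $\partial\Omega$ is locally a graph (Boas \cite{Bo1,Bo2}). Further sufficient conditions are given in \cite{DO,CZ}; see also \cite{Ch}. For the $\db$-Neumann Laplacian, the behaviour of the spectrum under perturbations of the domain was studied by Fu and Zhu \cite{FZ}.

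When $n=1$ the problem belongs to classical potential theory. Let $G_\Omega(z,w)$ be the Green function of $-\Delta$ with Dirichlet boundary conditions. By Schiffer's formula, $K_\Omega$ is a constant multiple of $\partial^2G_\Omega/\partial z\partial\bar w$, and the related approximation problems are settled in terms of capacity (Havin \cite{Ha}, Hedberg \cite{He}). When $n>1$ there is no such formula, and $G_\Omega$ is not even invariant under complex linear maps. Our main result says that it nevertheless gives the complete answer to Problem \ref{pb}.

For a bounded pseudoconvex open set $D$ and $1\le q\le n$, let $N_D^q$ be the $\db$-Neumann operator, that is, the inverse of $\db\db^*+\db^*\db$ on $L^2_{0,q}(D)$. Functions and forms on $D$ are always extended by zero. An operator attached to $D$ acts on $L^2(\C^n)$ by first restricting to $D$.

\begin{theorem}\label{th:main}
Let $\Omega$ and $\Omega_j$ be pseudoconvex open subsets of a fixed ball in $\C^n$, and suppose that $\{\Omega_j\}$ absorbs $\Omega$. Then the following are equivalent.
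\begin{enumerate}
\item $K_{\Omega_j}\to K_\Omega$ locally uniformly on $\Omega\times\Omega$.
\item $K_{\Omega_j,\varphi}\to K_{\Omega,\varphi}$ locally uniformly on $\Omega\times\Omega$, for every $\varphi$ which is psh on an open set containing $\Omega$ and all the $\Omega_j$.
\item For some $q\in\{1,\dots,n\}$, we have $N^q_{\Omega_j}g\to N^q_\Omega g$ in $L^2$ for all $g\in L^2_{0,q}(\Omega)$.
\item The convergence in $(3)$ holds for every $q\in\{1,\dots,n\}$.
\item $G_{\Omega_j}-G_\Omega\to0$ locally uniformly on $\Omega\times\Omega$.
\end{enumerate}
\end{theorem}

\begin{remark}
The operator $N^n_D$ is a multiple of the Green operator. So the theorem says that stability of the $\db$-complex in top degree is equivalent to its stability in any other degree. It fails if either $\Omega$ or the $\Omega_j$ are not pseudoconvex, and it fails if the pluricomplex Green function is used in $(5)$; see the Appendix.
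\end{remark}

One direction holds for perturbations of any kind, including those which make small holes all over $\Omega$. We use the symbol $G_D$ also for the Green operator of $D$, and write $P_D$ for the Bergman projection.

\begin{theorem}\label{th:suff}
Let $\Omega$ and $\Omega_j$ be pseudoconvex open subsets of a fixed ball in $\C^n$. Suppose that
\begin{equation}\label{eq:D}
G_{\Omega_j}g\to G_\Omega g\quad\text{in }L^2(\Omega),\qquad\forall\,g\in C_0^\infty(\Omega).
\end{equation}
Then the following hold.
\begin{enumerate}
\item If $\varphi$ is psh on an open set containing $\Omega$ and all the $\Omega_j$, then for every $f\in H^2(\Omega,\varphi)$ there are $f_j\in H^2(\Omega_j,\varphi)$ with
$\int_{\Omega\cup\Omega_j}|f_j-f|^2e^{-\varphi}\to0$.
\item $P_{\Omega_j}g\to P_\Omega g$ in $L^2$ for all $g\in L^2(\Omega)$, and $N^q_{\Omega_j}g\to N^q_\Omega g$ in $L^2$ for all $g\in L^2_{0,q}(\Omega)$ and $1\le q\le n$.
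\end{enumerate}
\end{theorem}

Condition \eqref{eq:D} is the stability of the Dirichlet problem, which has been studied in great detail since Keldysh \cite{Ke} (see \cite{AD,HP}). Every criterion from that theory now applies to the Bergman projection and the $\db$-Neumann operator. For instance, \eqref{eq:D} holds if the Newtonian capacity of the symmetric difference of $\Omega_j$ and $\Omega$ tends to zero. It also holds if the complements converge in the Hausdorff metric and satisfy a uniform capacity density condition \cite{BZ}.

We give two criteria of a complex analytic nature. Say that $\Omega_j\to\Omega$ \emph{in the sense of Carath\'eodory} if $\{\Omega_j\}$ absorbs $\Omega$ and every point of $\partial\Omega$ is a limit of points $p_j\notin\Omega_j$. For simply connected plane domains, Carath\'eodory's kernel theorem then gives the convergence of the Riemann maps, and hence of the Bergman kernels. The last conclusion holds in every dimension.

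\begin{corollary}\label{co:Runge}
Let $\Omega_j$ be pseudoconvex Runge open subsets of a fixed ball in $\C^n$ which converge to $\Omega$ in the sense of Carath\'eodory. Then $\Omega$ is pseudoconvex and $(1)$--$(5)$ of Theorem \ref{th:main} hold.
\end{corollary}

\begin{corollary}\label{co:sub}
Let $U$ be a bounded pseudoconvex domain, and let $h_j,h$ be psh functions on $U$ with $h_j\to h$ in $L^1_{\rm loc}(U)$. If $\Omega:=\{h<0\}\subset\subset U$, then $(1)$--$(5)$ of Theorem \ref{th:main} hold for $\Omega_j:=\{h_j<0\}$.
\end{corollary}

Here $h$ may be discontinuous, so $\Omega$ need not be hyperconvex. Jarnicki, Pflug and Zwonek \cite{JPZ} proved that bounded pseudoconvex balanced domains are Bergman complete. As an application of Corollary \ref{co:sub}, we remove the symmetry from their theorem.

\begin{corollary}\label{co:complete}
Let $h$ be a psh function on a bounded pseudoconvex domain $U$. If $\{h<0\}\subset\subset U$, then every component of $\{h<0\}$ is Bergman complete.
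\end{corollary}

To prove Theorem \ref{th:suff} we cut off near $\partial\Omega$ and solve a $\db$-equation on $\Omega_j$. The cut-off functions have to be built from psh functions on $\Omega_j$, whereas \eqref{eq:D} speaks only of the Laplacian. The key step is Proposition \ref{prop:cap}. It shows that on a pseudoconvex open set, a function with zero boundary values in the Sobolev sense also has zero boundary values in the sense of the Bedford--Taylor capacity, provided that its Dirichlet integrals against Monge--Amp\`ere forms are bounded. We obtain such bounds by B\l ocki's integration by parts \cite{Bl}. Similar integrals appear in the theory of the complex Sobolev space of Dinh--Sibony \cite{DS} and Vigny \cite{Vi}. For the converse in Theorem \ref{th:main} we combine Havin's duality argument \cite{Ha} with $L^2$-extension from complex lines, in the spirit of Pflug--Zwonek \cite{PZ}.

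\section{Preliminaries}

Let $\B_r$ be the ball of radius $r$ about the origin. After scaling, all the open sets in our theorems lie in $\B:=\B_1$. We put $d^c=\frac i2(\db-\partial)$. We fix a smooth function $\chi:\R\to[0,1]$ with
$$
\chi=1\ \text{ on }(-\infty,-2],\qquad \chi=0\ \text{ on }[-1,\infty),\qquad|\chi'|\le2 .
$$
The space $W^{1,2}_0(D)$ is the closure in $W^{1,2}(\C^n)$ of the real functions in $C_0^\infty(D)$. The following facts are standard (see \cite[Lemma 1.25]{HKM} and \cite[Theorems 6.2.1 and 9.1.3]{AH}).
\begin{enumerate}
\item[(S1)] If $\theta\in W^{1,2}(D)$ and $|\theta|\le\phi$ for some $\phi\in W^{1,2}_0(D)$, then $\theta\in W^{1,2}_0(D)$.
\item[(S2)] If $\theta\in W^{1,2}(\C^n)$ and the set $\{\theta=0\}$ has positive upper density at every point outside $D$, then $\theta\in W^{1,2}_0(D)$.
\end{enumerate}

We first put \eqref{eq:D} in the form of Mosco convergence, as in \cite{AD,HP}.

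\begin{lemma}\label{lm:mosco}
Condition \eqref{eq:D} holds if and only if both of the following hold.
\begin{enumerate}
\item[(I)] Every $\theta\in W^{1,2}_0(\Omega)$ is a limit in $W^{1,2}$ of functions $\theta_j\in C^\infty_0(\Omega_j)$.
\item[(O)] If $\theta_j\in W^{1,2}_0(\Omega_j)$ converge weakly in $W^{1,2}$ to $\theta$ along a subsequence, then $\one_\Omega\theta\in W^{1,2}_0(\Omega)$.
\end{enumerate}
It suffices to check {\rm(O)} when $|\theta_j|\le1$. If $\{\Omega_j\}$ absorbs $\Omega$, then {\rm(O)}, \eqref{eq:D} and condition $(5)$ of Theorem \ref{th:main} are equivalent.
\end{lemma}

\begin{proof}
For real $g\in C_0^\infty(\Omega)$ put $h_j=G_{\Omega_j}g$ and $h=G_\Omega g$. The $h_j$ are bounded in $W^{1,2}$. Let $\tilde h$ be a weak limit point.

Assume \eqref{eq:D}. Then $\tilde h=h$ on $\Omega$, and $\|\nabla h_j\|^2=\int gh_j\to\int gh=\|\nabla h\|^2$. Hence $\nabla\tilde h=0$ a.e.\ outside $\Omega$, so $\tilde h=h$, and $h_j\to h$ strongly in $W^{1,2}$. The functions $h$ are dense in $W^{1,2}_0(\Omega)$, which gives (I). For $\theta$ as in (O),
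$$
\int\nabla\theta\cdot\nabla h=\lim\int\nabla\theta_j\cdot\nabla h_j=\int g\theta .
$$
Let $\theta'$ be the projection of $\theta$ onto $W^{1,2}_0(\Omega)$ for the Dirichlet inner product. The left side equals $\int g\theta'$, so $\theta'=\one_\Omega\theta$.

Conversely, (O) gives $\one_\Omega\tilde h\in W^{1,2}_0(\Omega)$, and (I) gives $-\Delta\tilde h=g$ on $\Omega$. Thus $\tilde h=h$ on $\Omega$, and \eqref{eq:D} follows from Rellich's theorem. The reduction to $|\theta_j|\le 1$ is done by truncation and scaling.

If $\{\Omega_j\}$ absorbs $\Omega$, then (I) is automatic. For open $D\subset\subset\Omega$ and large $j$, both $G_{\Omega_j}$ and $G_\Omega$ lie between $G_D$ and $G_\B$ on $D\times D$. So their differences are harmonic and locally uniformly bounded on $\Omega\times\Omega$. They tend to zero locally uniformly if and only if they do so as distributions. This is equivalent to \eqref{eq:D}, because the $h_j$ are uniformly bounded.
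\end{proof}

Let $\mathcal P$ be the set of smooth psh functions on $\B_2$ with values in $[-1,0]$. For $\theta\in W^{1,2}_0(\B)$ define
$$
\E(\theta):=\sup_{w\in\mathcal P}\int d\theta\wedge d^c\theta\wedge(dd^cw)^{n-1}.
$$
This energy is lower semicontinuous for weak convergence in $W^{1,2}$. The choice $w=|z|^2/4-1$ shows that it dominates a multiple of $\int|\nabla\theta|^2$. The next inequality is of Hardy type; its Euclidean case is well known (see e.g.\ \cite{Ch}).

\begin{lemma}\label{lm:hardy}
Let $\rho<0$ be a bounded psh function on an open set $D\subset\B$, and put $\psi=-\log(-\rho)$. Then $\psi\in W^{1,2}_{\rm loc}(D)$. For $\theta\in W^{1,2}_0(D)$ and $T=(dd^cw)^{n-1}$ with $w\in\mathcal P$, we have
$$
\int_D\theta^2\,d\psi\wedge d^c\psi\wedge T\le4\int d\theta\wedge d^c\theta\wedge T .
$$
In particular, $\int_D\theta^2|\nabla\psi|^2\le4\int|\nabla\theta|^2$.
\end{lemma}

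\begin{proof}
Let $\theta\in C_0^\infty(D)$, and suppose that $\rho$ is smooth. Since $d\psi\wedge d^c\psi\le dd^c\psi$, the left side is at most
$$
\int\theta^2dd^c\psi\wedge T=-2\int\theta\,d\theta\wedge d^c\psi\wedge T,
$$
and the Cauchy--Schwarz inequality applies. For general $\rho$ we mollify and use weak lower semicontinuity. For general $\theta$ we use Fatou's lemma.
\end{proof}

\begin{lemma}\label{lm:MA}
Every pseudoconvex open set $D\subset\B$ carries a psh function $\rho_D$ with $-1\le\rho_D<0$ and $-\rho_D\ge G_D1$, such that $\phi_D:=(-\rho_D)^n$ satisfies
$$
\phi_D\in W^{1,2}_0(D),\qquad\E(\phi_D)\le C_n .
$$
Moreover, $\phi_D$ is the increasing limit of Lipschitz functions with compact support in $D$ and energy at most $C_n$.
\end{lemma}

\begin{proof}
Suppose first that $D$ is smooth and strongly pseudoconvex. By \cite{CKNS} there is a psh function $\rho\in C^\infty(\overline D)$ with
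$$
(dd^c\rho)^n=(dd^c|z|^2)^n,\qquad\rho|_{\partial D}=0 .
$$
The comparison principle gives $|z|^2-1\le\rho<0$ on $D$. The inequality between the arithmetic and geometric means gives $\Delta\rho\ge4n$, so $-\rho\ge G_D1$. For $w\in\mathcal P$ put
$$
J_k=\int_D(-\rho)^{k+1}(dd^c\rho)^{n-k}\wedge(dd^cw)^k,\qquad0\le k\le n-1 .
$$
If $k\ge1$, then $(-\rho)^{k+1}$ vanishes to second order on $\partial D$, and
$dd^c(-\rho)^{k+1}\ge-(k+1)(-\rho)^kdd^c\rho$. As $-1\le w\le0$, we obtain
$$
J_k=\int_Dw\,dd^c(-\rho)^{k+1}\wedge(dd^c\rho)^{n-k}\wedge(dd^cw)^{k-1}\le(k+1)J_{k-1}.
$$
Therefore
$$
n\int_D(-\rho)^{n-1}d\rho\wedge d^c\rho\wedge(dd^cw)^{n-1}=J_{n-1}\le n!\,J_0\le n!\int_\B(dd^c|z|^2)^n .
$$
Since $(-\rho)^{2n-2}\le(-\rho)^{n-1}$, this bounds $\E((-\rho)^n)$ by a constant $C_n$.

In general, exhaust $D$ by smooth strongly pseudoconvex open sets $D_k\subset\subset D_{k+1}$. The corresponding solutions decrease by the comparison principle, and we take $\rho_D$ to be their limit.
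\end{proof}

\begin{lemma}\label{lm:crit}
Let $\Omega\subset\B$ be pseudoconvex. Put $\psi=-\log(-\rho_\Omega)$ and $\kappa_t=\chi(\psi/t-3)$ for $t\ge1$. Suppose that $\theta\in W^{1,2}(\Omega)$, $|\theta|\le1$ and $\int_\Omega\theta^2|\nabla\psi|^2<\infty$. Then
$$
|\theta\kappa_t|\le e^{2nt}\phi_\Omega,\qquad\theta\kappa_t\in W^{1,2}_0(\Omega),\qquad\theta\kappa_t\to\theta\ \text{ in }W^{1,2}(\Omega)\quad(t\to\infty).
$$
In particular, $\theta\in W^{1,2}_0(\Omega)$.
\end{lemma}

\begin{proof}
We have $\kappa_t=1$ where $\psi\le t$, and $\kappa_t=0$ where $\psi\ge2t$. This gives the first inequality. The convergence follows from $|\nabla\kappa_t|\le2|\nabla\psi|/t$. The remaining assertion follows from (S1).
\end{proof}

We shall use the following facts from the Bedford--Taylor theory (\cite{BT}; see also \cite{GZ}). Put
$$
\capa(E)=\sup\Big\{\int_E(dd^cw)^n:\ w\in PSH(\B_2),\ -1\le w\le0\Big\}.
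$$
Suppose that uniformly bounded psh functions $v_k$ on $\B_2$ decrease, or increase a.e., to a psh function $v$. Then $(dd^cv_k)^n\to(dd^cv)^n$ weakly. Moreover, $v_k\to v$ in capacity on $\B_{3/2}$, that is, $\capa(\B_{3/2}\cap\{|v_k-v|>\delta\})\to0$ for every $\delta>0$. For $E\subset\B$, let $v_E$ be the upper semicontinuous regularization of
$$
\sup\{v\in PSH(\B_3):\ v\le0,\ v|_E\le-1\}.
$$
It is psh, takes values in $[-1,0]$, equals $-1$ on the interior of $E$, and tends to $0$ at $\partial\B_3$. The measure $(dd^cv_E)^n$ is supported in $\overline E$.

Finally, we recall two $L^2$-theorems.

\begin{theorem}[H\"ormander \cite{Ho}; see also {\cite[Chapter VIII]{De}}]\label{th:Ho}
Let $D$ be bounded and pseudoconvex, $\varphi$ psh on $D$, and $b$ smooth and strictly psh on $D$. Let $g$ be a $\db$-closed $(0,q)$-form with $L^2_{\rm loc}$ coefficients, $q\ge1$. Suppose that at almost every point
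$$
|\langle g,\beta\rangle|^2\le H\sideset{}{'}\sum_{|J|=q-1}\sum_{k,l}b_{k\bar l}\,\beta_{kJ}\overline{\beta_{lJ}}
$$
for all $(0,q)$-covectors $\beta$, where $He^{-\varphi-b}$ is integrable. Then there is $x$ with $\db x=g$ and $\int_D|x|^2e^{-\varphi-b}\le\int_DHe^{-\varphi-b}$.
\end{theorem}

For $a\in\C^{n-1}$, write $\Omega_a=\{\zeta\in\C:(a,\zeta)\in\Omega\}$ and $z=(z',z_n)$.

\begin{theorem}[Ohsawa \cite{Oh}]\label{th:OT}
Let $\Omega\subset\C^n$ be pseudoconvex, $f\in H^2(\Omega_a)$ and $r>0$. Then there is a holomorphic function $F$ on $\Omega$ with $F(a,\cdot)=f$ and
$$
\int_\Omega\frac{|F|^2}{(1+|z'-a|^2/r^2)^n}\le C_n\,r^{2n-2}\int_{\Omega_a}|f|^2 .
$$
\end{theorem}

The general case follows from the case $r=1$ by a dilation in $z'$.

\section{Proof of Theorem \ref{th:suff}}

Fix increasing compact sets $L_N\subset\Omega$ whose interiors exhaust $\Omega$. The following proposition is the link between the two potential theories.

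\begin{proposition}\label{prop:cap}
Let $\Omega\subset\B$ be pseudoconvex, and let $\phi\in W^{1,2}_0(\Omega)$ satisfy $0\le\phi\le1$ and $\E(\phi)<\infty$. Let $A\subset\Omega$ be an open set on which $\phi\ge c>0$ a.e. Put $A_N=A\setminus L_N$ and $v_N=v_{A_N}$. Then $v_N\to0$ a.e.
\end{proposition}

\begin{proof}
The functions $v_N$ increase a.e.\ to a psh function $v$ on $\B_3$. We have to show that $v=0$.

\emph{Step 1. Smooth approximation.} Fix $N$. Let $F$ run through increasing compact subsets of $A_N$ whose interiors exhaust $A_N$. Then $v_F$ decreases to $v_N$. The mollifications of $v_F$ belong to $\mathcal P$ and decrease to $v_F$, and $(dd^cv_F)^n$ is supported in $F$. By the convergence theorems recalled above, we can choose $w_N\in\mathcal P$ such that, with $\mu_N:=(dd^cw_N)^n$,
\begin{gather}
\capa\big(\B_{3/2}\cap\{|w_N-v_N|>1/N\}\big)<1/N,\label{eq:w1}\\
\mu_N(\B_{3/2}\setminus A_N)<1/N,\qquad\mu_N(\B_{3/2})>\int(dd^cv_N)^n-1/N.\label{eq:w2}
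\end{gather}
By \eqref{eq:w1}, $w_N\to v$ in capacity on $\B_{3/2}$.

\emph{Step 2. A limit functional.} For $w,w'\in\mathcal P$ put $y=w-w'$ and
$$
S=\sum_{k=0}^{n-1}(dd^cw)^k\wedge(dd^cw')^{n-1-k}\le2^{n-1}\Big(dd^c\frac{w+w'}2\Big)^{n-1}.
$$
Then $(dd^cw)^n-(dd^cw')^n=dd^cy\wedge S$. For $\theta\in W^{1,2}_0(\B)$, integration by parts and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:CS}
\Big|\int\theta\,\big[(dd^cw)^n-(dd^cw')^n\big]\Big|^2\le2^{n-1}\E(\theta)\int_\B dy\wedge d^cy\wedge S .
\end{equation}
Take $\xi\in C_0^\infty(\B_{3/2})$ with $\xi\ge0$ and $\xi=1$ on $\B$. For every $\delta>0$,
\begin{align*}
\int_\B dy\wedge d^cy\wedge S&\le\frac12\int y^2\,dd^c\xi\wedge S-\int\xi y\,dd^cy\wedge S\\
&\le C\int_{\B_{3/2}}|y|\,\big(dd^c(w+w'+|z|^2)\big)^n\\
&\le C'\Big(\delta+\capa\big(\B_{3/2}\cap\{|y|>\delta\}\big)\Big),
\end{align*}
where $C$ and $C'$ depend only on $n$. Apply this to $w_N$ and $w_M$. By Step 1 and \eqref{eq:CS}, the limit
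$$
\Lambda(\theta):=\lim_{N\to\infty}\int\theta\,d\mu_N
$$
exists whenever $\E(\theta)<\infty$. Moreover, there are numbers $\varepsilon_N\to0$, independent of $\theta$, such that
\begin{equation}\label{eq:unif}
\Big|\Lambda(\theta)-\int\theta\,d\mu_N\Big|\le\varepsilon_N\,\E(\theta)^{1/2}.
\end{equation}
Each $\mu_N$ has a smooth density. So $\Lambda$ has the following properties on functions of finite energy.
\begin{enumerate}
\item[(a)] $\Lambda$ is linear, and $\Lambda(\theta)\ge0$ if $\theta\ge0$ a.e.
\item[(b)] If $\theta_k\to\theta$ in $L^1$ and $\sup_k\E(\theta_k)<\infty$, then $\Lambda(\theta_k)\to\Lambda(\theta)$. This follows from \eqref{eq:unif}.
\item[(c)] If $\theta$ is bounded and has compact support in $\Omega$, then $\Lambda(\theta)=0$. This follows from \eqref{eq:w2}, since the support misses $A_N$ for large $N$.
\end{enumerate}

\emph{Step 3. $\Lambda(\phi)=0$.} By (b), (c) and the last assertion of Lemma \ref{lm:MA}, we have $\Lambda(\phi_\Omega)=0$. By Lemma \ref{lm:hardy}, Lemma \ref{lm:crit} applies to $\theta=\phi$. Lemma \ref{lm:hardy} also gives
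$$
\E(\phi\kappa_t)\le2\,\E(\phi)+\frac{32}{t^2}\,\E(\phi).
$$
Since $0\le\phi\kappa_t\le e^{2nt}\phi_\Omega$, property (a) gives $\Lambda(\phi\kappa_t)=0$. Letting $t\to\infty$ and using (b), we get $\Lambda(\phi)=0$.

It follows that $c\,\mu_N(A_N)\le\int\phi\,d\mu_N\to0$. By \eqref{eq:w2}, $\int(dd^cv_N)^n\to0$, and hence $(dd^cv)^n=0$ on $\B_3$. Since $v_1\le v\le0$, the function $v$ tends to $0$ at $\partial\B_3$. The comparison principle gives $v=0$.
\end{proof}

From now on we assume \eqref{eq:D}. We write $\rho_j=\rho_{\Omega_j}$, extended by zero.

\begin{lemma}\label{lm:limit}
Every subsequence of $\{\rho_j\}$ has a further subsequence which converges a.e.\ on $\Omega$ to a psh function $\sigma$ with $-1\le\sigma<0$. The function $\phi:=(-\sigma)^n$ belongs to $W^{1,2}_0(\Omega)$, and $\E(\phi)\le C_n$.
\end{lemma}

\begin{proof}
By Lemma \ref{lm:MA} we may assume that $(-\rho_j)^n$ converges weakly in $W^{1,2}$, and a.e., to a function $\Phi$ with $\E(\Phi)\le C_n$. Put $\sigma=-\Phi^{1/n}$ on $\Omega$. By (O), $\phi=\one_\Omega\Phi\in W^{1,2}_0(\Omega)$. Since $d\phi=\one_\Omega\,d\Phi$, we have $\E(\phi)\le C_n$. If $g\in C_0^\infty(\Omega)$ and $0\le g\le1$, then $-\rho_j\ge G_{\Omega_j}g$. Hence $-\sigma\ge G_\Omega g$, and so $\sigma<0$ a.e.

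It remains to show that $\sigma$ agrees a.e.\ with a psh function. Let $\theta\in C_0^\infty(\Omega)$ be real, and choose $\theta_j$ as in (I). As $|\rho_j|\le1$, Lemma \ref{lm:hardy} shows that $\theta_j\,d\rho_j$ is bounded in $L^2$. Thus $\theta_j\rho_j\to\theta\sigma$ weakly in $W^{1,2}$. It follows that $\sigma\in W^{1,2}_{\rm loc}(\Omega)$, and that
$$
\theta_j\,d\rho_j=d(\theta_j\rho_j)-\rho_j\,d\theta_j\ \longrightarrow\ \theta\,d\sigma\quad\text{weakly in }L^2 .
$$
For every positive $(n-1,n-1)$-form $T$ with constant coefficients, we get
$$
0\le\int\theta_j^2\,dd^c\rho_j\wedge T=-2\int\theta_j\,d\theta_j\wedge d^c\rho_j\wedge T\ \longrightarrow\ \langle dd^c\sigma\wedge T,\theta^2\rangle .
$$
So the convolutions of $\sigma$ with mollifiers of the form $\theta^2$ are psh, which proves the claim. The psh representative is negative everywhere by the maximum principle.
\end{proof}

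In the next two statements, $\varphi$ is as in Theorem \ref{th:suff}, $\|\cdot\|$ is the $L^2$-norm with weight $e^{-\varphi}$, and $0\le q\le n-1$. We fix a $(0,q)$-form $u$ on $\Omega$ such that $u$ and $f:=\db u$ have finite norm.

\begin{lemma}\label{lm:cut}
Let $D$ be one of the sets $\Omega_j$, and let $s_1,s_2\le0$ be bounded psh functions on $D$. Put $\tau=\chi(s_1)(1-\chi(s_2))$ on $D$. Let $\eta\in C_0^\infty(\Omega)$ with $0\le\eta\le1$, and let $f'$ be a $\db$-closed $(0,q+1)$-form on $D$ of finite norm. Then there is $u'$ on $D$ with $\db u'=f'$ and
$$
\|u'-\tau\eta u\|\le C\Big(\|f'-\tau\eta f\|+\big\|\tau|\db\eta|\,u\big\|+\|\chi'(s_1)u\|+\|\chi'(s_2)u\|\Big),
$$
where the norms are taken over $D$ and $C$ depends only on $n$.
\end{lemma}

\begin{proof}
Suppose first that $s_1$ and $s_2$ are smooth. The form $g=f'-\db(\tau\eta u)$ is $\db$-closed on $D$. It can be written as
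$$
g=g_0+\db s_1\wedge g_1+\db s_2\wedge g_2,\qquad g_0=f'-\tau\eta f-\tau\,\db\eta\wedge u,\qquad|g_i|\le|\chi'(s_i)|\,|u|\quad(i=1,2).
$$
Put $b=|z|^2+e^{s_1}+e^{s_2}$. Then $0\le b\le3$ and
$$
dd^cb\ge dd^c|z|^2+e^{s_1}ds_1\wedge d^cs_1+e^{s_2}ds_2\wedge d^cs_2 .
$$
We have $s_i\ge-2$ wherever $g_i\ne0$. So Theorem \ref{th:Ho} applies with $H=|g_0|^2+e^2(|g_1|^2+|g_2|^2)$. If $x$ is the resulting solution, take $u'=\tau\eta u+x$.

In general, we apply this to an exhaustion of $D$ by relatively compact pseudoconvex open sets, with mollifications decreasing to $s_1$ and $s_2$. The right sides converge by dominated convergence, and we pass to a weak limit.
\end{proof}

\begin{proposition}\label{prop:glue}
Let $f_j$ be $\db$-closed $(0,q+1)$-forms on $\Omega_j$ with $\|f_j-f\|\to0$. Then there are forms $u_j$ on $\Omega_j$ with $\db u_j=f_j$ and $\|u_j-u\|\to0$. Here the norms are taken over $\Omega\cup\Omega_j$.
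\end{proposition}

\begin{proof}
Let $d_j$ be the infimum of $\|u'-u\|$ over all solutions of $\db u'=f_j$ on $\Omega_j$. It suffices to show that $d_j\to0$ along any subsequence as in Lemma \ref{lm:limit}.

Fix $\varepsilon>0$. The set $A=\{z\in\Omega:\sigma(z)<-\varepsilon\}$ is open, and $\phi\ge\varepsilon^n$ on it. Let $v_N$ be as in Proposition \ref{prop:cap}. Choose $\eta_N\in C_0^\infty(\Omega)$ with $0\le\eta_N\le1$ and $\eta_N=1$ near $L_N$. We apply Lemma \ref{lm:cut} with
$$
s_1=\rho_j/\varepsilon,\qquad s_2=2v_N,\qquad\eta=\eta_N,\qquad f'=f_j .
$$
The function $\chi(\rho_j/\varepsilon)(1-\chi(2v_N))$ vanishes outside $\Omega_j$. As $j\to\infty$, it converges a.e.\ on $\Omega$ to
$$
\tau_N:=\chi(\sigma/\varepsilon)\,(1-\chi(2v_N)).
$$
We claim that $\tau_N\,\db\eta_N=0$. Indeed, a point where $\chi(\sigma/\varepsilon)\ne0$ and $\db\eta_N\ne0$ lies in $A\setminus L_N$. At such a point $v_N=-1$, so $\chi(2v_N)=1$.

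By dominated convergence we therefore have
$$
\limsup_{j\to\infty}d_j\le C\Big(\|(1-\tau_N\eta_N)u\|+\|(1-\tau_N\eta_N)f\|+\|\chi'(\sigma/\varepsilon)u\|+\|\chi'(2v_N)u\|\Big).
$$
Let $N\to\infty$. By Proposition \ref{prop:cap}, $\tau_N\eta_N\to\chi(\sigma/\varepsilon)$ and $\chi'(2v_N)\to0$ a.e.\ on $\Omega$. Finally let $\varepsilon\to0$. Since $\sigma<0$, the right side tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:suff}]
Assertion (1) is Proposition \ref{prop:glue} with $q=0$ and $f=f_j=0$.

For (2) we take $\varphi=0$. All limits below are in $L^2(\C^n)$. We have three approximation properties.
\begin{enumerate}
\item[(A)] Every $\db$-closed $L^2$ form $\alpha$ on $\Omega$ is a limit of $\db$-closed $L^2$ forms $\alpha_j$ on $\Omega_j$. In degrees less than $n$ this is Proposition \ref{prop:glue} with $f=f_j=0$. In degree $n$ we take $\alpha_j=\one_{\Omega_j}\alpha$, noting that (I) implies $|\Omega\setminus\Omega_j|\to0$.
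\item[(B)] For $u\in\Dom\db$ on $\Omega$, there are $u_j\in\Dom\db$ on $\Omega_j$ with $u_j\to u$ and $\db u_j\to\db u$. This follows from (A) and Proposition \ref{prop:glue}.
\item[(C)] For $\beta\in\Dom\db^*$ on $\Omega$, there are $\beta_j\in\Dom\db^*$ on $\Omega_j$ with $\beta_j\to\beta$ and $\db^*\beta_j\to\db^*\beta$. Indeed, $\db^*$ is the closure of its restriction to test forms, and (I) applies to the coefficients of a test form.
\end{enumerate}

Let $\Pi_j$ be the orthogonal projection onto the kernel of $\db$ on $\Omega_j$, in any degree. In degree zero it is $P_{\Omega_j}$. For a form $g$ of positive degree, let $S_jg$ be the minimal solution of $\db u=\Pi_jg$ on $\Omega_j$. Define $\Pi$ and $S$ in the same way for $\Omega$. By Theorem \ref{th:Ho}, the operators $S_j$ are uniformly bounded, and $\db$ and $\db^*$ have closed range. The definitions give
$$
S_j=S_j\Pi_j,\qquad S_j^*\Pi_j=0,\qquad S_j\db u=u-\Pi_ju,\qquad S_j^*\db^*\beta=\Pi_j\beta .
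$$
Also $N^q_{\Omega_j}=S_j^*S_j+S_jS_j^*$ on $(0,q)$-forms (see \cite{St}). The same formulas hold on $\Omega$.

Let $g$ be an $L^2$ form on $\Omega$. Write $g=\alpha+\db^*\beta$ with $\alpha=\Pi g$, and choose $\alpha_j$ and $\beta_j$ by (A) and (C). Then $g=\alpha_j+\db^*\beta_j+o(1)$, so
$$
\Pi_jg=\alpha_j+o(1)\to\Pi g .
$$
Applying this to $\beta$, we get
$$
S_j^*g=\Pi_j\beta_j+o(1)\to\Pi\beta=S^*g .
$$
If $g$ has positive degree, write $\Pi g=\db u$ and choose $u_j$ by (B). Then
$$
S_jg=S_j\db u_j+o(1)=u_j-\Pi_ju_j+o(1)\to u-\Pi u=Sg .
$$
Since $Sg$ and $S^*g$ are again forms on $\Omega$, it follows that $N^q_{\Omega_j}g\to N^q_\Omega g$.
\end{proof}

\section{Proof of Theorem \ref{th:main}}

The converse rests on the fact that holomorphic functions alone detect the boundary values of a Sobolev function.

\begin{proposition}\label{prop:nec}
Let $\Omega\subset\B$ be pseudoconvex, and let $\theta\in W^{1,2}(\C^n)$ be real with $|\theta|\le1$. Suppose that
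\begin{equation}\label{eq:orth}
\int_\Omega f\,\frac{\partial(\xi\theta)}{\partial\bar z_k}=0,\qquad\forall\,f\in H^2(\Omega),\ \ \xi\in C^\infty(\C^n),\ \ 1\le k\le n .
\end{equation}
Then $\one_\Omega\theta\in W^{1,2}_0(\Omega)$.
\end{proposition}

\begin{proof}
\emph{Step 1. Restriction to lines.} Let $g=\one_\Omega\,\partial(\xi\theta)/\partial\bar z_n$, where $\xi=1$ or $\xi=\bar z_n$. We claim that for a.e.\ $a\in\C^{n-1}$,
\begin{equation}\label{eq:slice}
\int_{\Omega_a}f\,g(a,\cdot)=0,\qquad\forall\,f\in H^2(\Omega_a).
\end{equation}
There is nothing to prove if $n=1$, so let $n>1$. In \eqref{eq:orth} we may multiply $\xi$ by any smooth function of $z'$. Hence
\begin{equation}\label{eq:cyl}
\int_{B\times\C}Fg=0\qquad\text{for every ball }B\subset\C^{n-1}\text{ and every }F\in H^2(\Omega).
\end{equation}
Regard $z'\mapsto g(z',\cdot)$ as a square integrable function with values in $L^2(\C)$. Almost every $a$ is a Lebesgue point of it: with $B_r=\{|z'-a|<r\}$,
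$$
\frac1{|B_r|}\int_{B_r}\|g(z',\cdot)-g(a,\cdot)\|_{L^2(\C)}^2\to0\qquad(r\to0).
$$
Fix such an $a$ and $f\in H^2(\Omega_a)$, and let $F_r$ be the extension given by Theorem \ref{th:OT}. Then $F_r\in H^2(\Omega)$, and $|B_r|^{-1}\int_{B_r\times\C}|F_r|^2$ is bounded independently of $r$. Put
$$
m_r(\zeta)=\frac1{|B_r|}\int_{B_r}F_r(z',\zeta).
$$
By \eqref{eq:cyl} and the Cauchy--Schwarz inequality, $\int_{\Omega_a}m_r\,g(a,\cdot)\to0$. The functions $m_r$ are bounded in $L^2(\C)$. By the mean value property, $m_r=f$ on any given compact subset of $\Omega_a$ once $r$ is small. So $m_r\to f$ weakly in $L^2(\Omega_a)$, and \eqref{eq:slice} follows.

\emph{Step 2. One variable.} Fix $a$ such that \eqref{eq:slice} holds for both choices of $\xi$, and such that $\theta(a,\cdot)$ lies in $W^{1,2}(\C)$ with the expected derivatives. On $\Omega_a$, write $\theta(a,\cdot)=\theta_0+y$, where $\theta_0\in W^{1,2}_0(\Omega_a)$ and $y\in W^{1,2}(\Omega_a)$ is real and harmonic. The relations \eqref{eq:slice} hold for $\theta_0$, so they hold for $y$:
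$$
\int_{\Omega_a}f\,y_{\bar\zeta}=0,\qquad\int_{\Omega_a}f\,(y+\bar\zeta\,y_{\bar\zeta})=0,\qquad\forall\,f\in H^2(\Omega_a).
$$
Taking $f=y_\zeta$ in the first relation shows that $y$ is locally constant. Taking $f=y$ in the second then gives $y=0$. Thus the restriction of $\theta(a,\cdot)$ to $\Omega_a$ belongs to $W^{1,2}_0(\Omega_a)$.

\emph{Step 3.} Let $\psi=-\log(-\rho_\Omega)$. We apply Lemma \ref{lm:hardy} in one variable on each such $\Omega_a$ and integrate in $a$. This gives
$$
\int_\Omega\theta^2\Big|\frac{\partial\psi}{\partial z_n}\Big|^2\le4\int_\Omega\Big|\frac{\partial\theta}{\partial z_n}\Big|^2 .
$$
The same holds for the other coordinates. Hence $\int_\Omega\theta^2|\nabla\psi|^2<\infty$, and Lemma \ref{lm:crit} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
The implications $(2)\Rightarrow(1)$ and $(4)\Rightarrow(3)$ are trivial. By Lemma \ref{lm:mosco}, (5) is equivalent to \eqref{eq:D} and to (O). So $(5)\Rightarrow(4)$ is contained in Theorem \ref{th:suff}.

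$(5)\Rightarrow(2)$. By the mean value inequality and Montel's theorem, every subsequence of $K_{\Omega_j,\varphi}$ has a further subsequence which converges locally uniformly on $\Omega\times\Omega$ to some $\widetilde K$. Fix $w\in\Omega$. The functions $k_j=K_{\Omega_j,\varphi}(\cdot,w)$ have bounded weighted norms, so they converge weakly in $L^2(\Omega,e^{-\varphi})$ to $\widetilde K(\cdot,w)$. For $f\in H^2(\Omega,\varphi)$, take $f_j$ as in Theorem \ref{th:suff}. With weighted inner products,
$$
f(w)=\lim f_j(w)=\lim\langle f_j,k_j\rangle=\lim\langle f,k_j\rangle=\langle f,\widetilde K(\cdot,w)\rangle .
$$
Therefore $\widetilde K=K_{\Omega,\varphi}$.

To deduce (5) from (1) or from (3), let $\theta_j\to\theta$ be as in (O), with $|\theta_j|\le1$. By Proposition \ref{prop:nec}, it suffices to verify \eqref{eq:orth}.

$(1)\Rightarrow(5)$. For $w\in\Omega$ put $k_j=K_{\Omega_j}(\cdot,w)$ and $k=K_\Omega(\cdot,w)$. Then $\|k_j\|^2=k_j(w)\to\|k\|^2$, and $k_j\to k$ weakly in $L^2(\Omega)$. Hence $k_j\to k$ in $L^2(\C^n)$. The functions $k$ span a dense subspace of $H^2(\Omega)$. So every $f\in H^2(\Omega)$ is a limit in $L^2(\C^n)$ of functions $f_j\in H^2(\Omega_j)$. Since $\theta_j\in W^{1,2}_0(\Omega_j)$, we have
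$$
\int f_j\,\frac{\partial(\xi\theta_j)}{\partial\bar z_k}=0 ,
$$
and \eqref{eq:orth} follows in the limit.

$(3)\Rightarrow(5)$. Choose a multi-index $J=\{k\}\cup J'$ of length $q$, and put
$$
\beta_j=\bar\xi\,\theta_j\,d\bar z_J,\qquad\beta=\one_\Omega\,\bar\xi\,\theta\,d\bar z_J .
$$
Then $\beta_j\in\Dom\db\cap\Dom\db^*$ on $\Omega_j$, and $\db\beta_j$ and $\db^*\beta_j$ are bounded in $L^2$. For $g\in L^2_{0,q}(\Omega)$,
$$
|\langle\beta_j,g\rangle|=\big|\langle\db\beta_j,\db N^q_{\Omega_j}g\rangle+\langle\db^*\beta_j,\db^*N^q_{\Omega_j}g\rangle\big|\le C\langle N^q_{\Omega_j}g,g\rangle^{1/2}.
$$
In the limit we get $|\langle\beta,g\rangle|\le C\|(N^q_\Omega)^{1/2}g\|$. Thus $\beta$ lies in the range of $(N^q_\Omega)^{1/2}$, which is $\Dom\db\cap\Dom\db^*$ on $\Omega$. For $f\in H^2(\Omega)$, the form $f\,d\bar z_{J'}$ is $\db$-closed. Hence $\langle f\,d\bar z_{J'},\db^*\beta\rangle=0$, which is \eqref{eq:orth}.
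\end{proof}

\section{Proofs of Corollaries \ref{co:Runge}, \ref{co:sub} and \ref{co:complete}}

We write $\delta_D$ for the distance to the complement of $D$.

\begin{proof}[Proof of Corollary \ref{co:Runge}]
Carath\'eodory convergence implies that $\delta_{\Omega_j}\to\delta_\Omega$ locally uniformly on $\Omega$. So $-\log\delta_\Omega$ is psh, and $\Omega$ is pseudoconvex. It remains to check (O).

Let $p\notin\Omega_j$. Every circle $\{p+e^{it}\nu:t\in\R\}$, $\nu\in\C^n$, meets the complement of $\Omega_j$. Otherwise its polynomial hull, which contains $p$, would lie in $\Omega_j$. So every $\theta_j\in C_0^\infty(\Omega_j)$ vanishes somewhere on each such circle. We apply Poincar\'e's inequality on these circles and integrate over $|\nu|<r$. This gives
\begin{equation}\label{eq:poin}
\int_{B(p,r)}\theta_j^2\le4\pi^2r^2\int_{B(p,r)}|\nabla\theta_j|^2 ,
\end{equation}
and the inequality extends to all $\theta_j\in W^{1,2}_0(\Omega_j)$.

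Now let $\theta_j\to\theta$ be as in (O). Fix $r>0$, and take a maximal $r$-separated subset of $\partial\Omega$. For large $j$, each of its finitely many points is within $r/4$ of a point outside $\Omega_j$. The balls of radius $3r$ about the latter points cover $\Omega\cap\{\delta_\Omega<r\}$, with overlap bounded in terms of $n$. Summing \eqref{eq:poin} over these balls and letting $j\to\infty$, we obtain
$$
\int_{\Omega\cap\{\delta_\Omega<r\}}\theta^2\le Cr^2,
$$
with $C$ independent of $r$. The functions $\theta\cdot\min\{1,(2\delta_\Omega/r-1)^+\}$ are therefore bounded in $W^{1,2}_0(\Omega)$. They tend to $\one_\Omega\theta$ in $L^2$ as $r\to0$, so (O) holds.
\end{proof}

\begin{remark}
The proof uses only that $\Omega_j$ contains the centre of every such circle that it contains. So the corollary also holds for pseudoconvex sets whose sections by complex lines have simply connected components.
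\end{remark}

\begin{proof}[Proof of Corollary \ref{co:sub}]
By Hartogs' lemma, $\{\Omega_j\}$ absorbs $\Omega$. Let $\theta_j\to\theta$ be as in (O), with $|\theta_j|\le1$. Along a subsequence, $h_j\to h$ and $\theta_j\to\theta$ a.e. Hence $\theta=0$ a.e.\ on $\{h>0\}$. Choose an open set $V$ with $\Omega\subset\subset V\subset\subset U$. After multiplying $\theta$ by a cut-off function equal to $1$ on $\Omega$, we may assume that it has compact support in $V$. We also replace $h$ by $\max\{h,-1\}$.

Every point is a Lebesgue point of a bounded subharmonic function. So for $c<c'$, the set $\{h>c\}$ has density $1$ at each point of $V$ where $h\ge c'$. By (S2), $\theta\in W^{1,2}_0(V\cap\{h<\varepsilon\})$ for every $\varepsilon>0$. We apply Lemma \ref{lm:hardy} to $h-\varepsilon$ on this set and let $\varepsilon\to0$. With $\psi=-\log(-h)$ on $\Omega$, we get
$$
\int_\Omega\theta^2|\nabla\psi|^2\le4\int|\nabla\theta|^2 .
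$$
Thus $\theta\,\chi(\psi/t-3)\to\theta$ in $W^{1,2}(\Omega)$ as $t\to\infty$. The cut-off factor, extended by zero, is a bounded Lipschitz function of $h$ which vanishes where $h\ge-e^{-2t}$. Since $h\in W^{1,2}(V)$, the product lies in $W^{1,2}(\C^n)$, and by (S2) it lies in $W^{1,2}_0(\Omega)$. This proves (O).
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:complete}]
Let $\Omega=\{h<0\}$ and $p\in\partial\Omega$. Put
$$
h_j=h+\frac1j\log\frac{|z-p|}{\operatorname{diam}U}.
$$
Then $\Omega_j=\{h_j<0\}$ contains $\Omega\cup\{p\}$. By Corollary \ref{co:sub} and Theorem \ref{th:suff}, the functions that are bounded near $p$ are dense in $H^2(\Omega)$.

Fix $r_0>0$ smaller than the distance from $\Omega$ to $\partial U$. For $z\in\Omega$, let $\ell$ be the complex line through $z$ and a nearest point of $\partial\Omega$. By the maximum principle, the components of $\Omega\cap\ell\cap B(z,r_0)$ are simply connected. By Koebe's theorem, the Bergman kernel of this section at $z$ is at least $(16\pi)^{-1}\delta_\Omega(z)^{-2}$. Theorem \ref{th:OT} and the localization of the Bergman kernel on bounded pseudoconvex open sets (see \cite{JP}) give $K_\Omega(z,z)\ge c\,\delta_\Omega(z)^{-2}$.

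It follows that $|f(z)|^2/K_\Omega(z,z)\to0$ as $z\to p$, first for a dense set of $f$ and then for all $f\in H^2(\Omega)$. As this holds for every $p\in\partial\Omega$, each component of $\Omega$ is Bergman complete by Kobayashi's criterion \cite{Ko}.
\end{proof}

\section{Appendix: Examples for Theorem \ref{th:main}}

\begin{example}
The sets $\Omega_j$ must be pseudoconvex.
\end{example}

Let $\Omega=\{|z_1|<|z_2|<1\}$, and let $\Omega_j$ be the $1/j$-neighbourhood of $\overline\Omega$. The exterior of $\Omega$ has positive density at every boundary point. So (O) holds by (S2), and the Green functions converge. Suppose that the Bergman kernels converged. As in the proof of $(1)\Rightarrow(5)$, the function $1/z_2\in H^2(\Omega)$ would then be a locally uniform limit of functions holomorphic on $\Omega_j$. This is impossible, because $\Omega_j$ contains the disc $\{0\}\times\D$.

\begin{example}
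The set $\Omega$ must be pseudoconvex.
\end{example}

Let $n\ge2$, $\Omega_j=\B$ and $\Omega=\B\setminus\{|z|\le1/2,\ \operatorname{Im}z_n=0\}$. The Bergman kernels coincide by Hartogs' extension theorem. The Green functions differ, since the removed set is not polar.

\begin{example}
Carath\'eodory convergence alone is not enough, even when $|\Omega_j\setminus\Omega|=0$.
\end{example}

Let $\Omega=(\D\setminus[0,1))\times\D^{n-1}$ and $\Omega_j=(\D\setminus\{k/j:0\le k<j\})\times\D^{n-1}$. These domains are pseudoconvex, and $\Omega_j\to\Omega$ in the sense of Carath\'eodory. But $K_{\Omega_j}=K_{\D^n}$ for all $j$. This kernel is bounded near the origin, whereas $K_\Omega$ is not.

\begin{example}
The Bergman kernels may converge although the pluricomplex Green functions do not converge pointwise to that of $\Omega$.
\end{example}

Let
$$
\Omega_j=\{z\in\C^2:\ |z_1^j-z_2^j|<1,\ |z|<2\}.
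$$
These are Runge domains which absorb $\D^2$. A point outside $\overline{\D^2}$ with $|z_1|\ne|z_2|$ lies outside $\Omega_j$ for large $j$. So $\Omega_j\to\D^2$ in the sense of Carath\'eodory, and Corollary \ref{co:Runge} applies. Since $\Omega_j$ is balanced, its pluricomplex Green function with pole at the origin is
$$
\max\Big\{\frac1j\log|z_1^j-z_2^j|,\ \log\frac{|z|}2\Big\}.
$$
At the point $(\zeta,\zeta)$ it equals $\log|\zeta|-\frac12\log2$ for every $j$, while the corresponding function of $\D^2$ equals $\log|\zeta|$.

\end{document}
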